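\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{paralist}
\usepackage[bookmarks]{hyperref}

\title{Spectra of recursive models via numberings of dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\0}{\emptyset}
\newcommand{\phe}{\varphi}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\SRM}{SRM}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
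We study which countable models of an uncountably categorical theory can be recursive. These models form a chain of length $\omega+1$, and the positions of the recursive ones make up the \emph{spectrum} of the theory. The spectra known so far belong to a few families of finite and cofinite sets. We prove that every $\Sigma_4$ subset of $\omega+1$ is a spectrum. The theory can be made strongly minimal and model complete if the set contains $\omega$, and also if it is nonempty and either $\Sigma_3$ or $\Pi_3$. It follows that Nies's upper bound for model complete theories is exact: the finite parts of their spectra are precisely the $\Sigma_4$ sets. The proof turns a $\Sigma_4$ definition into a numbering of dimensions, and the numbering into a language for vector spaces.
\end{abstract}

\section{Recursive models}

Fix a countable field, and suppose we hold a program for the five-dimensional vector space over it. Do we also have one for the four-dimensional space? If the program can multiply by scalars, we do: pick four independent vectors and list their span. A structure may, however, be a vector space in disguise. Its scalars are then definable, but nothing tells us which formulas define them. We shall see that in this situation the finite dimensions which have programs can be exactly the primes.

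The question belongs to the \emph{spectrum problem} of recursive model theory \cite{GK00,KNS97}, which asks which sets of countable models of an uncountably categorical theory can be its recursive models. The problem goes back to an example of Goncharov from 1978 \cite{Gon78}, and progress has come one family of examples at a time. We solve it for the finite-dimensional models of model complete theories (Corollary~\ref{cor: exact}), and we show that every $\Sigma_4$ set occurs for some theory (Theorem~\ref{thm: all}). Section~\ref{sec: beyond} says what remains of the general problem.

Our starting point is a theorem of Kjos-Hanssen, Stephan, and Teutsch \cite{KST10}. They obtain a numbering of a class of left-r.e.\ sets from a $\Sigma_3$ definition of its index set. Each potential witness for the definition runs its own attempt, and an attempt whose witness fails is diverted to a default member of the class. Here the attempts will build models, and the default will be the saturated model. The extra task is to design the theory so that a program can build no models other than those which the attempts provide.

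\paragraph{Notation.} We write $[0,\omega]$ for $\omega+1$, and we use interval notation for its subsets. The \emph{finite part} of $S\subseteq[0,\omega]$ is $S\cap[0,\omega)$. We call $S$ a $\Sigma_n$ or $\Pi_n$ set if its finite part is one. The function $\pair{\cdot,\cdot}$ is a recursive pairing bijection with $i\le\pair{i,x}$. We let $\F$ be a recursive algebraic closure of the two-element field $\F_2$, and $\rk_k Y$ is the dimension of the $k$-linear span of $Y$. Languages are one-sorted and recursive, and they may be infinite. An infinite structure is \emph{recursive} if its universe is $\omega$ and its atomic diagram is recursive. Given a language, $\N_0,\N_1,\dotsc$ is an effective list of the partial recursive structures for it. For other notions from recursion theory, see \cite{Soa87}.

By a \emph{categorical theory} we mean a complete theory which is $\aleph_1$-categorical but not $\aleph_0$-categorical. An infinite definable set is \emph{strongly minimal} if, in every elementary extension, each of its definable subsets is finite or cofinite. A theory is strongly minimal if the universe of its models is. A theory is \emph{model complete} if it proves each formula equivalent to an existential one.

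\begin{thm}[Baldwin, Lachlan \cite{BL71}]\label{thm: BL}
Up to isomorphism, the countable models of a categorical theory form an elementary chain $\M_0\prec\M_1\prec\dotsb\prec\M_\omega$. There are a number $m$, a formula $\psi(\bar y)$ isolating a complete type, and a formula $\chi(x,\bar y)$ such that for every $j\le\omega$ and every $\bar a$ satisfying $\psi$ in $\M_j$, the set $\chi(\M_j,\bar a)$ is strongly minimal and has dimension $m+j$ over $\bar a$.
\end{thm}

\begin{defn}
The \emph{spectrum} of a categorical theory $T$ is
\[
\SRM(T)=\{j\le\omega:\text{$\M_j$ has a recursive copy}\}.
\]
\end{defn}

Harrington \cite{Har74} and Khisamiev \cite{Khi74} proved that decidable theories have spectrum $[0,\omega]$. Goncharov \cite{Gon78} found the spectrum $\{0\}$, and Kudaibergenov \cite{Kud80} found $[0,n]$. Khoussainov, Nies, and Shore \cite{KNS97} added $[0,\omega)$ and $[1,\omega]$. Nies \cite{Nie99} obtained $\{1\}$ and, with Hirschfeldt, $[1,\alpha)$ for $2\le\alpha\le\omega$. Hirschfeldt, Khoussainov, and Semukhin \cite{HKS06} obtained $\{\omega\}$. Using Hrushovski amalgamation, Andrews \cite{And11} reached $\{0,\omega\}$, and Andrews and Mermelstein \cite{AM21} reached $[0,n]\cup\{\omega\}$. Work of Andrews and Lempp on disintegrated theories contributes $\{1,\omega\}$. To our knowledge it has remained open whether a spectrum can be infinite and co-infinite, and even whether $\{2\}$ or $\{0,2\}$ is a spectrum.

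\section{Spectra, index sets, and numberings}

If we identify $j<\omega$ with the sequence $1^j0^\omega$ and $\omega$ with $1^\omega$, then subsets of $[0,\omega]$ become classes of left-r.e.\ sets. Numberings for such classes take the following form.

\begin{defn}
A \emph{left-r.e.\ numbering} of $S\subseteq[0,\omega]$ \emph{relative to $Z$} is a map $i\mapsto\sup_s f(i,s)$ with range $S$, where $f\colon\omega^2\to\omega$ is $Z$-recursive.
\end{defn}

Nies \cite{Nie99} proved that every spectrum is $\Sigma_3$ relative to $\0^{(\omega)}$, and that the spectrum of a model complete theory is $\Sigma_4$. We repeat the calculation, since it also yields a numbering.

\begin{prop}\label{prop: upper}
Let $T$ be a categorical theory with a recursive model.
\begin{enumerate}[\scshape (i)]
\item $\SRM(T)$ has a left-r.e.\ numbering relative to $\0^{(\omega+1)}$.
\item \textup{(Nies)} If $T$ is model complete, then $\SRM(T)$ is $\Sigma_4$.
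\end{enumerate}
\end{prop}

\begin{proof}
Fix a recursive model $\N$ of $T$, and let $I$ be the set of $e$ such that $\N_e$ is total and satisfies $T$. For $e\in I$, define $j(e)$ by $\N_e\cong\M_{j(e)}$. By Theorem~\ref{thm: BL}, for finite $j$ we have $j(e)\ge j$ iff
\begin{equation}\label{eqn: dimension}
\text{for some $\bar a$ satisfying $\psi$, the set $\chi(\N_e,\bar a)$ has $m+j$ elements independent over $\bar a$.}
\end{equation}

\textsc{(i)} The elementary diagrams of the total $\N_e$ are uniformly recursive in $\0^{(\omega)}$. Relative to this oracle, $I$ is $\Pi_1$ by comparison with $\N$, algebraic dependence is $\Sigma_1$, and \eqref{eqn: dimension} is $\Sigma_2$. Hence $\0^{(\omega+1)}$ can list $I$ and approximate each $j(e)$ from below.

\textsc{(ii)} A model complete theory is axiomatized by its $\forall\exists$ sentences. So $e\in I$ iff $\N_e$ is total and satisfies each $\forall\exists$ sentence true in $\N$, which is a $\Pi_3$ condition. In a model of $T$, an element is algebraic over a tuple iff it satisfies an existential formula over that tuple which has finitely many solutions. This is $\Sigma_2$, so \eqref{eqn: dimension} is $\Sigma_3$. Therefore $(\exists e)\,[e\in I\ \&\ j(e)=j]$ is $\Sigma_4$.
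\end{proof}

\begin{rem}\label{rem: lm}
There is an infinite $\Delta_2$ subset of $[0,\omega)$ with no left-r.e.\ numbering, that is, one which is not limitwise monotonic \cite{KNS97}. Relativizing to $\0^{(\omega+1)}$, we find a set which obeys Nies's general bound and is not a spectrum.
\end{rem}

For the converse direction we need numberings with an additional property. A program which builds a model of our theory will be able to switch between finitely many of our attempts, and switching must not produce a new dimension.

\begin{defn}
Let $\rho\colon\omega^2\to\omega$ be $\0'$-recursive with $\rho(i,n)\le n$. A \emph{mixture} of $\rho$ is a value $\liminf_n\rho(i_n,n)\in[0,\omega]$, where $i_0,i_1,\dotsc$ is any bounded sequence. We call $\rho$ a \emph{schedule} for $S\subseteq[0,\omega]$ if
\begin{enumerate}[\scshape (i)]
\item every member of $S$ equals $\liminf_n\rho(i,n)$ for some $i$, and
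\item every mixture of $\rho$ belongs to $S$.
\end{enumerate}
\end{defn}

\noindent
In this case $i\mapsto\liminf_n\rho(i,n)$ is a left-r.e.\ numbering of $S$ relative to $\0''$. The next lemma adapts the passage from index sets to numberings in \cite{KST10}.

\begin{lemma}\label{lem: schedule}
A nonempty $\Sigma_4$ set $S\subseteq[0,\omega]$ has a schedule in each of the following cases:
\begin{compactenum}[\scshape (i)]
\item $\omega\in S$,
\item $S$ is finite,
\item $S$ has an infinite $\Pi_3$ subset.
\end{compactenum}
\end{lemma}

\begin{proof}
The representation of $\Sigma_3$ sets \cite{Soa87}, relativized to $\0'$, gives a $\0'$-recursive predicate $E$ such that for finite $j$,
\[
j\in S\iff(\exists x)\,(\exists^\infty n)\,E(j,x,n).
\]
We may assume that $E(j,0,n)$ is always false. Say that $\pair{j,x}$ \emph{fires} at $n$ if $j\le n$ and $E(j,x,n)$ holds.

\textsc{(i)} Let $\rho(\pair{j,x},n)$ be $j$ if $\pair{j,x}$ fires at $n$, and $n$ otherwise. The lower limit of row $\pair{j,x}$ is $j$ if the pair fires infinitely often, and $\omega$ if it does not. So each member of $S$ is the lower limit of a row. If a mixture $v$ is finite, then a single row takes the value $v$ infinitely often. Hence some $\pair{v,x}$ fires infinitely often, and $v\in S$.

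From now on assume that $\omega\notin S$. For \textsc{(ii)}, list $S$ recursively as $j_0,j_1,\dotsc$ and let $\rho(i,n)=\min\{j_i,n\}$.

\textsc{(iii)} Let $Y\subseteq S$ be infinite and $\Pi_3$. Choose a $\0'$-recursive predicate $E'$ with $y\in Y$ iff $(\exists^\infty m)\,E'(y,m)$. For $n=\pair{y,m}$, put $y_n=y$ if $E'(y,m)$ holds and $y_n=n$ otherwise. Then $y_n\le n$, and the values occurring infinitely often among the $y_n$ are exactly the members of $Y$. Define
\[
\rho(\pair{j,x},n)=
\begin{cases}
j&\text{if $\pair{j,x}$ fires at $n$;}\\
y_n&\text{if it does not fire at $n$ and $y_n\ge j$;}\\
n&\text{otherwise.}
\end{cases}
\]
This value is at least $j$ when $n\ge j$. So row $\pair{j,x}$ has lower limit $j$ if the pair fires infinitely often. Any value which some row takes infinitely often lies in $S$, and therefore all finite mixtures lie in $S$. Finally, given a bounded sequence $i_0,i_1,\dotsc$, take $y\in Y$ above all its terms. Then $\rho(i_n,n)\le y$ whenever $y_n=y$, so the mixture is finite.
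\end{proof}

\section{Vector spaces in disguise}

Our models will be vector spaces over $\F$. Andrews and Medvedev \cite{AM14} showed that a modular strongly minimal group in a finite language has spectrum $\0$, $\{0\}$, or $[0,\omega]$, so we must use infinitely many relation symbols. Their meanings will be given by finite objects of the following kind.

\begin{defn}
Let $k$ be a finite subfield of $\F$. The \emph{annihilator} of a tuple $\bar u=(u_1,\dotsc,u_r)$ in a $k$-vector space is
\[
\Ann_k(\bar u)=\{(a_1,\dotsc,a_r)\in k^r:a_1u_1+\dotsb+a_ru_r=0\}.
\]
A \emph{$k$-pattern} of arity $r$ is a set of subspaces of $k^r$. It \emph{holds} of $\bar u$ if $\Ann_k(\bar u)$ belongs to it.
\end{defn}

A $k$-pattern is expressed by a quantifier-free formula in the language of $k$-vector spaces. Injective $k$-linear maps therefore preserve both its truth and its falsity. If $k\subseteq L$, then $\Ann_k(\bar u)=\Ann_L(\bar u)\cap k^r$ in every $L$-vector space, and so we may regard a $k$-pattern as an $L$-pattern.

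In the examples of \cite{Gon78,Kud80}, a model of small dimension can be built without knowing how a relation of large arity behaves on independent tuples. We shall need more freedom than that: we want to change the dimension of a finite piece of a model while keeping everything we have said about it. The next lemma permits this. Part~\textsc{(i)} on its own is a form of the existence of maximum rank distance codes \cite{Gab85}.

\begin{lemma}\label{lem: position}
Let $k$ and $k'$ be finite subfields of $\F$, let $U_0,\dotsc,U_n$ be finite $k$-vector spaces, and let $c_0,\dotsc,c_n\ge1$. We can effectively find a finite subfield $L$ of $\F$ with $k\subsetneq L$ and $k'\subseteq L$, together with injective $k$-linear maps $\phe_b\colon U_b\to L^{c_b}$, such that the following hold.
\begin{enumerate}[\scshape (i)]
\item $\rk_L\phe_b(Y)=\min\{\rk_kY,c_b\}$ for every $Y\subseteq U_b$.
\item Let $r>\max\{c_0,\dotsc,c_n\}$, and let each of $\bar u\in U_b^r$ and $\bar v\in U_{b'}^r$ be a $k$-independent tuple. If $\Ann_L(\phe_b\bar u)=\Ann_L(\phe_{b'}\bar v)$, then $b=b'$ and $\bar v=a\bar u$ for some nonzero $a\in k$.
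\end{enumerate}
\end{lemma}

\begin{proof}
Identify $U_b$ with the column space $k^{m_b}$. We look for a $c_b\times m_b$ matrix $\Phi_b$ over $\F$ to serve as $\phe_b$. An independent $r$-tuple in $U_b$ is an $m_b\times r$ matrix $A$ over $k$ of rank $r$, and the map $x\mapsto xA$ takes the row vectors in $\F^{m_b}$ onto $\F^r$. We make finitely many demands on the matrices.
\begin{enumerate}[(a)]
\item If $A$ is an independent $r$-tuple in $U_b$ and $r\le c_b$, then $\Phi_bA$ has rank $r$.
\item Suppose that $r>\max\{c_0,\dotsc,c_n\}$, that $A$ and $B$ are independent $r$-tuples in $U_b$ and $U_{b'}$, and that $b\ne b'$ or $B\notin kA$. Then the rows of $\Phi_bA$ and the first row of $\Phi_{b'}B$ are $c_b+1$ independent vectors.
\end{enumerate}
Demand (a) gives \textsc{(i)}, and hence injectivity. Demand (b) gives \textsc{(ii)}, since matrices with the same kernel have the same row space.

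Each single demand can be met. For (a), and for (b) with $b\ne b'$, this follows from the surjectivity noted above. Consider (b) with $b=b'$. It suffices to find $x$ such that $xA$ and $xB$ are independent. We then take $x$ as the first row of $\Phi_b$, and we choose the other rows using surjectivity and $c_b+1\le r$.

Suppose there is no such $x$. Then $xB=a(x)\cdot xA$ for some $a(x)\in\F$ whenever $xA\ne0$. If $xA$ and $yA$ are independent, then $a(x)=a(x+y)=a(y)$. As $r\ge2$, the function $a$ is constant on $\{x:xA\ne0\}$. This set spans $\F^{m_b}$, so $B=aA$. Comparing entries gives $a\in k$, contrary to the hypothesis of (b).

Thus each demand follows from the nonvanishing of some minor which is a nonzero polynomial in the entries of $\Phi_0,\dotsc,\Phi_n$. Since $\F$ is infinite, the product of these polynomials is nonzero at some point. Search for matrices meeting all demands, and take $L$ large enough to contain their entries.
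\end{proof}

\section{From schedules to theories}

\begin{thm}\label{thm: main}
If $S\subseteq[0,\omega]$ has a schedule, then $S=\SRM(T)$ for some model complete, strongly minimal theory $T$.
\end{thm}

Fix a schedule $\rho$ for $S$, with a recursive approximation satisfying $\rho_s(i,n)\le n$. The language has the function symbol $+$ and, for each $s$, two relation symbols $G_s$ and $H_s$ of arity $s+2$. We construct a tower of finite fields, patterns for the relation symbols, and a sequence of attempts at recursive models. We call the attempts \emph{builders}. Builder $b=\pair{i,x}$ follows row $i$ of the schedule, and we write $i(b)=i$.

The idea is as follows. Level $n$ of the construction is responsible for one field extension $k_n\subsetneq k_{n+1}$. It offers a relation $G$ which means ``independent over $k_n$.'' An opponent $\N_e$ which hopes to be a model must eventually assert $G$ of its first independent tuple. We then choose $k_{n+1}$ afresh, and we shrink $G$ to the annihilators of those tuples for which builders have asserted it. The opponent must now imitate one of these builders at level $n$. Builders with $i(b)>e$ assert nothing while this is going on, so the opponent has only finitely many rows to imitate. Its dimension will thus be governed by a mixture.

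\paragraph{The data.} Before stage $s$ there are \emph{levels} $0,\dotsc,\ell-1$ and builders $0,\dotsc,\ell-1$ for some $\ell\le s$, and we have:
\begin{itemize}
\item finite fields $\F_2=k_0\subsetneq k_1\subsetneq\dotsb\subsetneq k_\ell$ inside $\F$;
\item patterns for $G_t$ and $H_t$, for all $t<s$;
\item for each level $n$, the last stage $t_n$ at which it acted, a generator $\theta_n$ of the multiplicative group of $k_{n+1}$, and sets $Q_n\subseteq P_n\subseteq\{0,\dotsc,n\}$;
\item for each builder $b$, a finite $k_\ell$-vector space $U_b$ whose universe is an initial segment of $\omega$, and a finite set $D_b$ of \emph{declarations} $R(\bar u)$ or $\neg R(\bar u)$, where $R$ is a relation symbol and $\bar u$ is in $U_b$.
\end{itemize}
The set $P_n$ holds the opponents which level $n$ considers, and $Q_n$ holds those for which it is waiting.

The \emph{test} for $e$ at level $n$ is the following partial computation. Treat $\N_e$ as if it were a $k_n$-vector space under $+$. If $n>0$, compute $\theta_{n-1}x$ for $x\ne0$ by searching for $y$ and $\bar w$ such that $H_{t_{n-1}}(x,y,\bar w)$ holds in $\N_e$, and returning $y$. This gives all scalars in $k_n$. Find the \emph{test tuple} $\bar z=(z_1,\dotsc,z_r)$, where $r=t_n+2$ and $z_p$ is the least number outside the $k_n$-span of $z_1,\dotsc,z_{p-1}$. We say that $e$ \emph{passes} level $n$ at stage $s$ if, within $s$ steps, $\bar z$ is found and $G_{t_n}(\bar z)$ is seen to be true in $\N_e$.

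\paragraph{Stage $s$.} A level $n<\ell$ \emph{requires attention} if
\begin{compactenum}[(a)]
\item $\rho_s(i,n)\ne\rho_{t_n}(i,n)$ for some $i\le n$, or
\item some $e\in Q_n$ passes level $n$.
\end{compactenum}
Let $n$ be the least such level, or let $n=\ell$ if there is none. Level $n$ now \emph{acts}.
\begin{description}
\item[\normalfont\emph{Step 1.}] Discard all levels and builders above $n$. If $n=\ell$, create level $n$ with
\[
P_n=\{0,\dotsc,n\}\setminus\bigcup_{m<n}Q_m,
\]
and create builder $n$ with $U_n=\{0\}$ and $D_n=\0$. If $n=\ell$ or (a) holds, set $Q_n=P_n$. Otherwise the level acts \emph{for} the least $e\in Q_n$ which passes: remove $e$ from $Q_n$, and put all members of $P_n$ below $e$ into $Q_n$.

\item[\normalfont\emph{Step 2.}] Regard $U_0,\dotsc,U_n$ as $k_n$-vector spaces. Apply Lemma~\ref{lem: position} with $k=k_n$, with $k'$ the field of size $2^{n+1}$, and with $c_b=1+\rho_s(i(b),n)$. Set $k_{n+1}=L$ and choose $\theta_n$. For each $b\le n$, enlarge the initial segment $U_b$ so that $\phe_b$ extends to a bijection onto $L^{c_b}$. Use this bijection to make $U_b$ a $k_{n+1}$-vector space.

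\item[\normalfont\emph{Step 3.}] Call a symbol \emph{$n$-young} if it was introduced after all stages so far at which a level below $n$ acted. Give each $n$-young symbol $R$ the new pattern
\begin{equation}\label{eqn: pattern}
\{\Ann_{k_{n+1}}(\bar u):b\le n\text{ and }R(\bar u)\in D_b\},
\end{equation}
where the annihilator is computed in the new $U_b$.

\item[\normalfont\emph{Step 4.}] Introduce the symbols $G_s$ and $H_s$ with the patterns
\begin{align*}
G_s(\bar x)&\iff\text{$\bar x$ is $k_n$-independent},\\
H_s(\bar x)&\iff\text{$\bar x$ is $k_n$-independent and $x_2=\theta_nx_1$}.
\end{align*}
Set $t_n=s$ and $\ell=n+1$.

\item[\normalfont\emph{Step 5.}] Builder $b\le n$ is \emph{frozen} if some $Q_m$ with $b\le m\le n$ has a member less than $i(b)$. Each builder $b$ which is not frozen adds to $D_b$ all declarations now true in $U_b$ for the symbols introduced so far.
\end{description}
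This ends the construction, which is recursive. We first check that no declaration ever has to be withdrawn.

\begin{lemma}\label{lem: invariant}
The following hold at the end of each stage, for all $n\le\ell$ and $b<\ell$.
\begin{compactenum}[\scshape (i)]
\item Each $n$-young symbol has arity at least $n+2$ and holds only of $k_n$-independent tuples.
\item Each other symbol introduced so far has a $k_n$-pattern.
\item Every declaration in $D_b$ is true in $U_b$.
\end{compactenum}
\end{lemma}

\begin{proof}
We use induction on stages. Suppose that level $n$ acts at stage $s$.

The tuples in \eqref{eqn: pattern} were $k_n$-independent before this stage, by \textsc{(i)} and \textsc{(iii)}, and Step~2 keeps them so. Hence every pattern assigned at this stage holds only of $k_n$-independent tuples. The new symbols have arity $s+2\ge n+2$. All symbols which receive patterns at this stage are $m$-young for every $m\le n$, and the fields $k_0,\dotsc,k_n$ are unchanged. This proves \textsc{(i)} and \textsc{(ii)} for indices up to $n$. After the stage no symbol is $(n+1)$-young, and all patterns are $k_{n+1}$-patterns, which covers the index $n+1$.

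Now consider \textsc{(iii)}. Declarations about symbols which are not $n$-young stay true by \textsc{(ii)}, because $\phe_b$ is injective and $k_n$-linear. Let $R$ be an old symbol which is $n$-young. Its positive declarations are true by \eqref{eqn: pattern}. Suppose that a declaration $\neg R(\bar v)\in D_{b'}$ has become false. Then $\bar v$ has the same annihilator over $k_{n+1}$ as some $\bar u$ with $R(\bar u)\in D_b$. In particular $\bar v$ is $k_n$-independent. The arity of $R$ exceeds $n+1$, and $c_0,\dotsc,c_n\le n+1$. So Lemma~\ref{lem: position}\,\textsc{(ii)} gives $b=b'$ and $\bar v=a\bar u$ for a nonzero $a\in k_n$. But then $\bar u$ and $\bar v$ had equal annihilators before this stage too, and the two declarations could not both have been true.
\end{proof}

\begin{lemma}\label{lem: finite}
Each level $n$ has a last stage $s_n$ at which it acts, and $s_0<s_1<\dotsb$.
\end{lemma}

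\begin{proof}
Put $s_{-1}=-1$, and assume the claim below $n$. Level $n$ is created at stage $s_{n-1}+1$ and is never again discarded. It acts only finitely often on account of (a). Each of its other later actions decreases $\sum_{e\in Q_n}2^e$.
\end{proof}

Write $K_n$ for the final value of $k_n$. By Step~2, $\bigcup_nK_n=\F$. The data of level $n$, and the patterns of all symbols introduced by stage $s_n$, do not change after that stage. Since level $n$ never again requires attention,
\begin{equation}\label{eqn: correct}
\rho_{s_n}(i,n)=\rho(i,n)\quad\text{for all $i\le n$.}
\end{equation}
The final patterns turn each $\F$-vector space into a structure for our language. All nonzero $\F$-vector spaces are elementarily equivalent, and we let $T$ be their common theory in this language.

\begin{lemma}\label{lem: theory}
The theory $T$ is strongly minimal and model complete. Its models are the nonzero $\F$-vector spaces, their scalars are definable, and $\M_j$ is the space of dimension $1+j$. In each recursive model of $T$, scalar multiplication is $\0'$-recursive.
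\end{lemma}

\begin{proof}
The symbol $H_{s_n}$ keeps the pattern from Step~4. We have $\theta_n\notin K_n$, so in an infinite space every pair $(x,\theta_nx)$ with $x\ne0$ extends to $K_n$-independent tuples of all greater lengths. Therefore
\begin{equation}\label{eqn: scalar}
y=\theta_nx\iff x=y=0\ \text{ or }\ (\exists\bar w)\,H_{s_n}(x,y,\bar w).
\end{equation}
Each nonzero scalar is a power of some $\theta_n$, so its graph is existentially definable. Thus $T$ is the theory of nonzero $\F$-vector spaces in a definitionally equivalent language. This identifies the models and gives strong minimality. Every formula is equivalent to a quantifier-free one in the language of vector spaces. Replacing its terms by existentially quantified variables, we obtain an existential formula of our language. Finally, $\0'$ computes $s_n$ and $\theta_n$, and so \eqref{eqn: scalar} gives the last claim.
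\end{proof}

\begin{lemma}\label{lem: builders}
$S\subseteq\SRM(T)$.
\end{lemma}

\begin{proof}
Let $j=\liminf_n\rho(i,n)$. A number in the final $Q_m$ is excluded from the final $P_n$ for all $n>m$, so it belongs to only one of the final sets $Q_m$. Choose $b$ with $i(b)=i$ so large that no final $Q_m$ with $m\ge b$ has a member less than $i$. Builder $b$ is never discarded after stage $s_b$. For $n\ge b$ it is not frozen at stage $s_n$, because all levels present at the end of that stage are in their final states.

Let $V_n$ be $U_b$ at the end of stage $s_n$. By \eqref{eqn: correct}, it is a $K_{n+1}$-vector space of dimension $d_n=1+\rho(i,n)$. For $n>b$, all maps applied in Step~2 after stage $s_{n-1}$ are $K_n$-linear. So $V_{n-1}$ is a $K_n$-subspace of $V_n$, and Lemma~\ref{lem: position}\,\textsc{(i)} at stage $s_n$ gives
\begin{equation}\label{eqn: builder rank}
\rk_{K_{n+1}}Y=\min\{\rk_{K_n}Y,d_n\}\quad\text{for $Y\subseteq V_{n-1}$.}
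\end{equation}
The union $V$ of the spaces $V_n$ is an $\F$-vector space with universe $\omega$.

Each finite subset of $V$ lies in almost all $V_n$, so $\dim V\le\liminf_nd_n$. Conversely, suppose that $m\ge b$ and $d_n\ge d$ for all $n\ge m$. By \eqref{eqn: builder rank}, a set of $d$ elements of $V_m$ which is independent over $K_{m+1}$ stays independent over each later field. Hence $\dim V=\liminf_nd_n=1+j$.

It remains to see that $V$ is recursive in our language. Run the construction from stage $s_b$ on. Sums in $U_b$ never change once defined, and $D_b$ only grows. At the end of stage $s_n$, by Lemma~\ref{lem: invariant}\,\textsc{(iii)} and Step~5, $D_b$ consists of exactly those declarations about $V_n$ and the symbols introduced so far which are true in $V$. So we can decide $R(\bar u)$ by waiting for it or its negation to enter $D_b$.
\end{proof}

In the last lemma we keep one element of an opposing model out of the closure of its basis. Forcing an opponent's element to be generic is also the method of \cite{And11,AM21,HKS06}, for other geometries.

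\begin{lemma}\label{lem: opponents}
$\SRM(T)\subseteq S$.
\end{lemma}

\begin{proof}
Let $\N_e$ be a recursive model of $T$ of dimension $1+j$. After stage $s_{n-1}$, the test for $e$ at level $n$ uses the true $K_n$-scalars of $\N_e$, by \eqref{eqn: scalar}. Its search for a test tuple succeeds, since $K_n$ is finite and $\N_e$ is infinite.

The number $e$ lies in no final $Q_n$. Indeed, $G_{s_n}$ keeps the meaning ``independent over $K_n$,'' so $e$ passes level $n$ at all large stages. If $e$ were in the final $Q_n$, the level would require attention after $s_n$. It follows that $e$ lies in the final $P_n$ for every $n\ge e$.

Fix $n\ge e$. Then $e$ enters $Q_n$ at stage $s_{n-1}+1$. Let $u\le s_n$ be the last stage at which it leaves $Q_n$, and let $t$ be the last stage before $u$ at which level $n$ acts. Thus $s_{n-1}<t<u$, and $G_t(\bar z)$ holds in $\N_e$ for the test tuple $\bar z$ of length $t+2\ge n+2$.

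We claim that $Q_n$ has a member not exceeding $e$ at the end of every stage $v$ with $t\le v<s_n$. For $v<u$, the number $e$ itself is such a member. For $v\ge u$, consider the next action of level $n$ after $v$. It does not return $e$ to $Q_n$. By Step~1, it must then be an action for some $e'<e$, and this $e'$ was in $Q_n$ at the end of stage $v$. The claim follows.

So every builder $b\le n$ with $i(b)>e$ is frozen at stages $t,\dotsc,s_n-1$, and has declared nothing about $G_t$ when stage $s_n$ begins. The symbol $G_t$ is $n$-young at that stage, and it receives its final pattern from \eqref{eqn: pattern}. Hence
\[
\Ann_{K_{n+1}}(\bar z)=\Ann_{K_{n+1}}(\phe_b\bar u)
\]
for one of the maps $\phe_b$ of stage $s_n$ with $i(b)\le e$, and for some $\bar u$ in its domain. Put $i_n=i(b)$ and $d_n=1+\rho(i_n,n)$, and let $Z_n$ be the $K_n$-span of $\bar z$. The assignment $\bar z\mapsto\phe_b\bar u$ extends to an isomorphism of the $K_{n+1}$-spans, which takes $Z_n$ into the range of $\phe_b$. By Lemma~\ref{lem: position}\,\textsc{(i)} and \eqref{eqn: correct},
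\begin{equation}\label{eqn: opponent rank}
\rk_{K_{n+1}}Y=\min\{\rk_{K_n}Y,d_n\}\quad\text{for $Y\subseteq Z_n$.}
\end{equation}

The test tuple is increasing, and $Z_n$ contains every number up to its last entry. So each finite subset of $\N_e$ lies in almost all $Z_n$, and \eqref{eqn: opponent rank} gives $1+j\le\liminf_nd_n$.

Suppose that this inequality is strict. Then $\N_e$ has a finite basis $B$. Choose $m\ge\max\{e,|B|\}$ such that $B\subseteq Z_n$ and $d_n>|B|$ for all $n\ge m$. For such $n$, let $y_n$ be the least number outside the $K_n$-span of $B$. The test tuple is $K_n$-independent and longer than $|B|$, so one of its entries lies outside this span. Hence $y_n\in Z_n$. By \eqref{eqn: opponent rank}, the set $B\cup\{y_n\}$ is independent over $K_{n+1}$, and so $y_{n+1}=y_n$. Thus $y_m$ lies outside the $\F$-span of $B$, a contradiction.

Therefore $j=\liminf_n\rho(i_n,n)$. Since $i_n\le e$, this is a mixture, and $j\in S$.
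\end{proof}

\noindent
Lemmas~\ref{lem: theory}, \ref{lem: builders}, and \ref{lem: opponents} prove Theorem~\ref{thm: main}. We can now match Nies's bound.

\begin{cor}\label{cor: exact}
For $X\subseteq[0,\omega)$, the following are equivalent:
\begin{enumerate}[\scshape (i)]
\item $X$ is $\Sigma_4$.
\item $X\cup\{\omega\}$ is the spectrum of a model complete, strongly minimal theory.
\item $X$ is the finite part of the spectrum of a model complete categorical theory.
\end{enumerate}
\end{cor}

\begin{proof}
Lemma~\ref{lem: schedule}\,\textsc{(i)} and Theorem~\ref{thm: main} show that \textsc{(i)} implies \textsc{(ii)}, which clearly implies \textsc{(iii)}. Proposition~\ref{prop: upper}\,\textsc{(ii)} closes the cycle.
\end{proof}

\begin{cor}\label{cor: three}
Every nonempty $\Sigma_3$ or $\Pi_3$ subset of $[0,\omega]$ is the spectrum of a model complete, strongly minimal theory.
\end{cor}

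\begin{proof}
An infinite $\Sigma_3$ set has an infinite $\Delta_3$ subset. So case \textsc{(ii)} or \textsc{(iii)} of Lemma~\ref{lem: schedule} applies.
\end{proof}

\noindent
Examples include $\{2\}$, $\{0,2\}$, $[2,\omega]$, the even numbers, and the halting set.

\section{Removing the saturated model}

For an arbitrary $\Sigma_4$ set, we used $\M_\omega$ to absorb the failed attempts. We can exclude it afterwards by joining two disguises of the same vector space. The isomorphism between them will only be $\0'$-recursive, so we hide it with extensions in the style of Marker \cite{Mar89}. Goncharov and Khoussainov \cite{GK04} introduced this use of Marker's extensions, along with a version of the following lemma.

\begin{lemma}[Goncharov, Khoussainov \cite{GK04}]\label{lem: one-one}
If a $\Sigma_2$ set $R$ has an infinite recursive subset, then some bijection $g\colon\omega\to R$ has a co-r.e.\ graph.
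\end{lemma}

\begin{proof}
Let $C=\{c_0<c_1<\dotsb\}$ be the recursive subset. Choose uniformly recursive sets $R_s$ such that $v\in R\setminus C$ iff $v\in R_s$ for almost all $s$. Call $\pair{v,t}$ \emph{good} if $t$ is least such that $v\in R_s$ for all $s\ge t$. The numbers which are not good form an infinite r.e.\ set. List it recursively, without repetition, as $a_0,a_1,\dotsc$. Put $g(\pair{v,t})=v$ for good pairs, and $g(a_m)=c_m$. Then $g$ is a bijection onto $R$. We have $g(a)\ne c_m$ iff $a\ne a_m$. For $v\notin C$, we have $g(a)\ne v$ iff $a$ is not a good pair with first entry $v$. Both conditions are r.e.
\end{proof}

\begin{thm}\label{thm: all}
Every $\Sigma_4$ subset of $[0,\omega]$ is the spectrum of a categorical theory.
\end{thm}

\begin{proof}
By Corollary~\ref{cor: exact}, we need only treat a $\Sigma_4$ set $X\subseteq[0,\omega)$. Use the construction for Theorem~\ref{thm: main} to obtain theories $T$ and $T'$ with spectra $X\cup\{\omega\}$ and $[0,\omega)$. Write them in disjoint languages, with addition replaced by its graph. Given a nonzero $\F$-vector space $V$, let $V^*$ be the disjoint union of the following four sets, each named by a unary predicate:
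\begin{compactenum}[\scshape (i)]
\item $V$, as a model of $T$;
\item a copy $V'=\{x':x\in V\}$ of $V$, as a model of $T'$;
\item $A=\{(x,y')\in V\times V':x\ne y\}$;
\item $B=\{(a,x,y')\in A\times V\times V':a\ne(x,y')\}$.
\end{compactenum}
The only further relation is the graph of the inclusion $B\to A\times V\times V'$.

The inclusion $A\to V\times V'$ is definable in $V^*$, since it sends $a$ to the only pair $(x,y')$ for which $(a,x,y')$ is missed by $B$. In the same way, the map $x\mapsto x'$ is then definable. Thus first-order sentences express that these maps are well defined, that both inclusions are injective, and that $x\mapsto x'$ is an isomorphism of vector spaces. Every model of the complete theory $T^*$ of $V^*$ is therefore isomorphic to $W^*$, where $W$ is its first part. Conversely, $W^*$ is uniformly interpretable in $W$, so it satisfies $T^*$ for every nonzero $W$. As $W^*$ and $W$ have the same cardinality, $T^*$ is categorical. Its model $\M_j$ is $V^*$ for $V$ of dimension $1+j$.

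If this $V^*$ has a recursive copy, then so do its first two parts. Hence $j\in\SRM(T)\cap\SRM(T')=X$.

Conversely, let $j\in X$, and take recursive models $V$ of $T$ and $V'$ of $T'$ of dimension $1+j$. Matching two finite bases and using Lemma~\ref{lem: theory}, we get a $\0'$-recursive linear isomorphism $f\colon V\to V'$. The set $R=\{(x,y):y\ne f(x)\}$ is $\Sigma_2$. The pairs of the zero vector with a nonzero vector form an infinite recursive subset of it. Take $g$ from Lemma~\ref{lem: one-one}, and represent $A$ by $\omega$ through $g$. Then $B$ corresponds to the infinite r.e.\ set $\{(a,x,y):g(a)\ne(x,y)\}$, and we represent it by $\omega$ through a recursive enumeration without repetition. The result is a recursive copy of $V^*$.
\end{proof}

Table~\ref{table} collects our results.

\begin{table}[h]
\begin{center}
\small
\begin{tabular}{|l|c|c|}
\hline
\textsf{Nonempty set $S\subseteq[0,\omega]$} & \textsf{Model complete*} & \textsf{Arbitrary}\\ \hline
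$\Sigma_3$ or $\Pi_3$ & yes [\ref{cor: three}] & yes\\ \hline
$\Sigma_4$, containing $\omega$ & yes [\ref{cor: exact}] & yes\\ \hline
$\Sigma_4$, with an infinite $\Pi_3$ subset & yes [\ref{lem: schedule}, \ref{thm: main}] & yes\\ \hline
any other $\Sigma_4$ set & open & yes [\ref{thm: all}]\\ \hline
not $\Sigma_4$ & no [\ref{prop: upper}] & see Section~\ref{sec: beyond}\\ \hline
\end{tabular}
\caption{Is $S$ the spectrum of a categorical theory of the given kind? *Each positive answer in this column comes from a strongly minimal theory.}
\label{table}
\end{center}
\end{table}

\section{Beyond the fourth level}\label{sec: beyond}

We have not characterized the spectra of arbitrary categorical theories. They include all $\Sigma_4$ sets, and the nonempty ones have left-r.e.\ numberings relative to $\0^{(\omega+1)}$. Marker's extensions suggest a way to climb higher. However, applying them to each of our infinitely many relations would add infinitely many disjoint infinite predicates. Elementary extensions could then have any number of elements outside all of these, and categoricity would be lost.

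\begin{ques}
Is there a spectrum which is not $\Sigma_4$? Is every $\Sigma_4$ subset of $[0,\omega)$ the spectrum of a model complete theory?
\end{ques}

\end{document}
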